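# Shelling dense subcomplexes of buildings, and Abramenko's sphericity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a set of chambers in a sufficiently thick finite building is shellable as soon as it contains almost all of every panel that it meets. This yields Abramenko's 1996 conjecture that opposite complexes in sufficiently thick spherical Moufang buildings are spherical, which was open in types $F_4,E_6,E_7,E_8$. We give explicit thickness bounds in these types. As a consequence, every $(k+1)$-spherical Kac–Moody group over a sufficiently large finite field is of type $\mathrm F_k$.

## 1. Introduction

Let $\Delta$ be a spherical building of rank $n$, hence of dimension $n-1$. For a set $X$ of chambers, let $\langle X\rangle$ be the subcomplex that they generate. For a simplex $a$, let $O(a)$ be the set of chambers opposite some chamber containing $a$. The *opposite complex* is $\Delta^0(a)=\langle O(a)\rangle$. An $m$-dimensional complex is *spherical* if it is $(m-1)$-connected.

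Abramenko [Ab, Conjecture 1] conjectured that $\Delta^0(a)$ is spherical whenever $\Delta$ is Moufang and sufficiently thick. These complexes control the finiteness properties of Kac–Moody groups. They are also the links of a family of high-dimensional expanders [OV].

### Previous results

* Abramenko [Ab], extending work with Abels [AA], proved sphericity for the classical buildings of types $A_n,C_n,D_n$. His hypothesis is that panels have more than $2^{n-1}$ chambers in type $A_n$, and more than $2^{2n-1}$ otherwise.
* In a Moufang polygon, the complex opposite a chamber is connected, with four small finite exceptions [Ab, AVM].
* Sphericity was extended to generalized Phan geometries of types $A_n,B_n,C_n$ in [DGM, KW]. Oppenheim and Valentiner-Branth [OV] made Abramenko's argument quantitative, again in classical types.
* Marchionna [Ma] recently proved the analogue of the conjecture for rational homology, for finite Moufang buildings of all types. Her hypothesis on the thickness parameters is $q_{\min}/\sqrt{q_{\max}}>2(n-1)$. The proof uses Garland's method, which does not detect torsion. She deduced that sufficiently thick $(k+1)$-spherical twin building lattices are of type $\mathrm{FP}_k(\mathbb Q)$. She obtained type $\mathrm F_k$ when all spherical subdiagrams are classical and $q_{\min}\ge 2^{2r-1}$, where $r$ is the rank.

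### New results

In a finite thick building of type $(W,S)$, all $s$-panels have the same size $q_s+1$. Put $q=\min_s q_s$. The *$s$-neighbours* of a chamber are the other $q_s$ chambers in its $s$-panel.

**Definition.** A set $X$ of chambers is *$\varepsilon$-dense* if it is nonempty and, for all $c\in X$ and $s\in S$, at most $\varepsilon q_s$ of the $s$-neighbours of $c$ lie outside $X$.

Such a set may miss entire residues.

**Theorem A.** *For every $n$ there is $\varepsilon_n>0$ with the following property. If $\Delta$ is a finite thick building of rank at most $n$ with $q\ge1/\varepsilon_n$, and $X$ is $\varepsilon_n$-dense, then $\langle X\rangle$ is shellable. In particular, it is spherical and homotopy Cohen–Macaulay.*

No group action or algebraic description of $X$ is assumed.

**Theorem B (Abramenko's conjecture).** *For every $n$ there is $t_n$ with the following property. If $\Delta$ is a spherical Moufang building of rank $n$ whose panels have at least $t_n$ chambers, then $\Delta^0(a)$ is spherical for every simplex $a$. If $\Delta$ is finite, then $\Delta^0(a)$ is shellable.*

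The constant $\varepsilon_n$ is effective but extremely small. For sphericity alone, a second argument gives much better bounds.

**Theorem C.** *Let $\Delta$ be a finite thick building of type $F_4,E_6,E_7$ or $E_8$ and rank $n$. If $q\ge n|W|/2$, then every $\Delta^0(a)$ is spherical.*

| Type | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| Sufficient $q$ | 2,304 | 155,520 | 10,160,640 | 2,786,918,400 |

We do not claim that these bounds are optimal. In classical types our contribution is shellability, not a better threshold for sphericity.

**Theorem D.** *Let $k\ge1$. Let $G$ act by type-preserving automorphisms on a thick twin building of finite rank with finite panels. Suppose that:*

1. *$G$ is transitive on pairs of opposite chambers, with finite stabilizers;*
2. *every set of at most $k+1$ simple reflections generates a finite group;*
3. *every panel has at least $1+1/\varepsilon_{k+1}$ chambers.*

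*Then $G$ and its chamber stabilizers are of type $\mathrm F_k$.*

This applies to split Kac–Moody groups over finite fields. It removes the restriction to classical subdiagrams in [Ab, Ma], and its threshold depends only on $k$, not on the rank.

### Method

The starting point is Woodroofe's shelling of coset posets [Wo]. The order complex of the coset poset of $\mathbb F_p^n$ is itself an opposite complex, with $a$ the hyperplane at infinity. Woodroofe labels chains by the pivot positions of row echelon forms, and then makes additional choices to resolve ties between equally labelled chains.

Pivot positions record position relative to a fixed flag. In Section 3 we define a pivot label relative to an arbitrary dense set $Y$, in any type. The ties that matter are confined to proper residues, where induction resolves them. This extends any shelling of $Y$ to a larger dense set. Section 4 constructs a shellable $Y$ to start from.

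Our hierarchies of density thresholds are related to the "fat faces" of Evra and Kaufman [EK]. Other borrowed ideas are credited where they occur.

## 2. Preliminaries

We use standard facts on buildings [AB] and Coxeter groups [BB]. We identify a building with its set of chambers, and write $\delta$ for the Weyl distance and
$$\Gamma_w(c)=\{c':\delta(c,c')=w\}.$$

The symbol $\le$ denotes the right weak order: $v\le u$ if $\ell(v)+\ell(v^{-1}u)=\ell(u)$. Its meet is $\wedge$. The Bruhat order is $\le_B$. For finite $W$, put $M=|W|$ and $N=\ell(w_0)$, where $w_0$ is the longest element.

Suppose $\Delta$ is finite and thick, and $w=s_1\cdots s_l$ is reduced. Then $\Gamma_w(c)$ has $q_w=q_{s_1}\cdots q_{s_l}$ elements. Start at $c$ and move successively to a uniformly random $s_i$-neighbour, for $i=1,\dots,l$. The endpoint of this *random gallery* is uniform in $\Gamma_w(c)$. Considering its first exit from $X$ gives:

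**Lemma 2.1.** *If $X$ is $\varepsilon$-dense and $c\in X$, then at most a proportion $N\varepsilon$ of each $\Gamma_w(c)$ lies outside $X$.*

A linear order on a finite set $X$ of chambers is a shelling of $\langle X\rangle$ exactly when the following holds.

> **(Sh)** If $c\in X$, $K\subseteq S$, and the $K$-residue of $c$ contains an earlier chamber of $X$, then $c$ has an earlier $s$-neighbour in $X$ for some $s\in K$.

Indeed, (Sh) says that every face of $c$ already present lies in a codimension-one face of $c$ already present. We call $X$ shellable if it has such an order.

Fix a base chamber $o$. The *gate* of a residue is its unique chamber closest to $o$. For $c\in\Gamma_u(o)$ and $v\le u$, let $\pi_vc$ be the unique chamber of $\Gamma_v(o)$ on a minimal gallery from $o$ to $c$. The fibre of $\pi_v:\Gamma_u(o)\to\Gamma_v(o)$ over $b$ is $\Gamma_{v^{-1}u}(b)$. Also, $\pi_v\pi_xc=\pi_vc$ for $v\le x\le u$.

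Call a set *star-shaped* if it is closed under all the maps $\pi_v$. The next lemma is Björner's argument for shelling buildings [Bj].

**Lemma 2.2.** *A finite nonempty star-shaped set is shellable.*

*Proof.* Order it by distance from $o$, breaking ties arbitrarily. Suppose the $K$-residue of $c\in\Gamma_u(o)$ contains an earlier chamber. Then $c$ is not its gate, so $us<u$ for some $s\in K$. The chamber $\pi_{us}c$ is an earlier $s$-neighbour. ∎

In Sections 3–5, $\Delta$ is finite and thick.

## 3. The pivot labelling

**Proposition 3.1.** *Let $0<\theta<1$ and $q\ge2M\theta^{-N}$. Let $Y\subseteq X$, where $X$ is $\varepsilon$-dense and $Y$ is $\eta$-dense with $N\eta<\theta^N$. Put $\varepsilon'=\varepsilon+2M\theta$. Suppose that $\varepsilon'<1$ and that every $\varepsilon'$-dense subset of every proper residue is shellable. Then every shelling of $Y$ extends to a shelling of $X$.*

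*Proof.* Put $Z=\Delta\setminus Y$. Let $a_w(c)$ be the proportion of the Bruhat ball
$$B_w(c)=\bigcup_{v\le_Bw}\Gamma_v(c)$$
that lies in $Z$. Define
$$Z_w=\{c:a_w(c)\ge\theta^{\ell(w)}\},\qquad J(w)=\{s\in S:\ell(sw)<\ell(w)\}.$$
These sets have three properties.

**(a)** *$Z_e=Z$, every $Z_w$ is contained in $Z$, and $Z_{w_0}=\varnothing$.*

The first assertion is immediate. For $c\in Y$, Lemma 2.1 gives $a_w(c)\le N\eta<\theta^N$, which proves the second. The third follows because $a_{w_0}$ is constant and $Y\neq\varnothing$.

**(b)** *$Z_w$ is a union of $J(w)$-residues.*

Let $s\in J(w)$. The Bruhat interval below $w$ is stable under left multiplication by $s$. If $c'$ is an $s$-neighbour of $c$, then $\delta(c',x)\in\{\delta(c,x),s\delta(c,x)\}$ for all $x$. Hence $B_w(c')=B_w(c)$.

**(c)** *If $s\notin J(w)$ and $c\notin Z_{sw}$, then at most $2\theta q_s$ of the $s$-neighbours of $c$ lie in $Z_w$.*

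Let $b_w(c)$ be the proportion of $\Gamma_w(c)$ that lies in $Z$. The subword property gives $q_v\le q_w/q$ for $v<_Bw$. Hence $|a_w-b_w|\le M/q$, and likewise for $sw$.

By the random gallery description, the mean of $b_w$ over the $s$-neighbours of $c$ is $b_{sw}(c)$. So the mean of $a_w$ over these neighbours is at most
$$a_{sw}(c)+2M/q\le\theta^{\ell(w)+1}+\theta^N\le2\theta^{\ell(w)+1}.$$
Markov's inequality proves (c).

**The label.** Fix a linear order $\prec$ on $W$ that refines length. For $c\in Z$, let $\lambda(c)$ be the last $w$ with $c\in Z_w$. By (a), this exists and differs from $w_0$. In particular, $J(\lambda(c))\ne S$.

Let $c\in X\setminus Y$ have label $w$, and let $s\in S$. We claim:

> If $v\succ w$, or if $v=w$ and $s\notin J(w)$, then at most $2\theta q_s$ of the $s$-neighbours of $c$ lie in $Z_v$.

If $s\notin J(v)$, then $sv\succ w$, so $c\notin Z_{sv}$ and (c) applies. If $s\in J(v)$, then $v\succ w$, so $c\notin Z_v$. By (b), no $s$-neighbour then lies in $Z_v$. This proves the claim.

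Sum over $v$, and discard also the neighbours outside $X$. We obtain:

1. If $s\notin J(w)$, then all but at most $\varepsilon'q_s<q_s$ of the $s$-neighbours of $c$ lie in $X$ and either belong to $Y$ or have label $\prec w$.
2. If $s\in J(w)$, then all but at most $\varepsilon'q_s$ of them lie in $X$ and have label exactly $w$. Here we use (b) again.

**The order.** A *block* is a nonempty set $\{c\in (X\setminus Y)\cap R:\lambda(c)=w\}$, where $R$ is a $J(w)$-residue. The blocks partition $X\setminus Y$. By (2), each block is $\varepsilon'$-dense in its proper residue $R$, so it is shellable.

List $Y$ first, in its given order. Then list the blocks by increasing label, each in a shelling order.

Condition (Sh) holds for the chambers of $Y$. Let $c$ have label $w$, and let $K\subseteq S$. If $K\not\subseteq J(w)$, then (1) supplies an earlier neighbour. If $K\subseteq J(w)$, then by (b) all chambers of the $K$-residue of $c$ lie in $Z$ and have label $\succeq w$. Any earlier chamber of $X$ in this residue therefore belongs to the block of $c$. So (Sh) follows from the shelling of that block. ∎

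When $Y=O(c_0)$ for a chamber $c_0$, the set $\{w:c\in Z_w\}$ encodes the relative position of $c$ and $c_0$. In type $A$, that position is the sequence of pivot sets used in [Wo].

## 4. A shellable dense core

Fix a chamber $o$ and abbreviate $\Gamma_v=\Gamma_v(o)$. Give the real functions on $\Gamma_{w_0}$ the $L^2$-norm of the uniform probability measure.

Let $L_v$ be the subspace of functions that factor through $\pi_v$. All fibres of $\pi_v$ have the same size, so we identify $L_v$ isometrically with the functions on $\Gamma_v$. Let $P_v$ be the orthogonal projection onto $L_v$.

If $v\le u$, then $L_v\subseteq L_u$, and $P_v$ acts on $L_u$ by averaging over the fibres of $\Gamma_u\to\Gamma_v$.

For operators, write $T\approx T'$ if $\|T-T'\|$ is bounded by a function of $(W,S)$ and $q$ that tends to $0$ as $q\to\infty$.

**Lemma 4.1.** *$P_vP_{v'}\approx P_{v\wedge v'}$ for all $v,v'\in W$.*

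*Proof.* **The rank two case.** Suppose that $s\ne t$ and $us,ut<u$. Let $m$ be the order of $st$, and let $r$ be the longest element of the subgroup generated by $s,t$. Then $us\wedge ut=ur$. We first show that
$$P_{us}P_{ut}\approx P_{ur}.\tag{4.1}$$

All three projections vanish on $L_u^\perp$. The set $\Gamma_u$ is partitioned into the sets $\Omega=\Gamma_r(b)$ with $b\in\Gamma_{ur}$, and the projections act separately on each $\Omega$. Call their restrictions $Q_s,Q_t,Q$. Then $Q$ averages over $\Omega$, while $Q_s$ averages over an $s$-panel with its gate removed, and similarly for $Q_t$.

Let $T=Q_sQ_tQ_s\cdots$, with $m$ factors. A $Q_s$-step can be coupled with a step to a uniform $s$-neighbour so that they differ with probability $1/q_s$. Hence the row of $T$ indexed by $c$ is within total variation distance $m/q$ of the uniform distribution on $\Gamma_r(c)$.

The sets $\Gamma_r(c)$ and $\Omega$ both have size $q_r$. They lie in the same rank two residue, which has at most $q_r(1+2m/q)$ chambers. Their uniform distributions are therefore within distance $2m/q$.

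It follows that the absolute row sums of $T-Q$ are at most $6m/q$. The same holds for columns, since the transpose of $T$ is also an alternating product. By the Schur test, $\|T-Q\|\le6m/q$.

The operators $E=Q_s-Q$ and $F=Q_t-Q$ are orthogonal projections, and $T-Q=EFE\cdots$ with $m$ factors. Thus
$$\|Q_sQ_t-Q\|^{2m}=\|EF\|^{2m}=\|(EFE)^m\|\le\|T-Q\|\le 6m/q.$$
This proves (4.1).

**The general case.** We prove the lemma for $v,v'\le u$ by induction on $\ell(u)$. If $v$ or $v'$ equals $u$, the two sides are equal. Otherwise $v\le us<u$ and $v'\le ut<u$ for some $s,t\in S$. If $s=t$, induction applies.

If $s\neq t$, put $x=us\wedge ut$, so that $v\wedge v'\le x$. Use (4.1), followed by the induction hypothesis for $us$, $ut$ and $x$:
$$P_vP_{v'}=P_vP_{us}P_{ut}P_{v'}\approx(P_vP_x)(P_xP_{v'})\approx P_{v\wedge x}P_{x\wedge v'}\approx P_{v\wedge v'}.\qquad∎$$

**Proposition 4.2.** *Given $(W,S)$ and $0<\eta\le1$, there is $\varepsilon>0$ such that, if $q\ge1/\varepsilon$, every $\varepsilon$-dense set $X$ contains a shellable $\eta$-dense set $Y$.*

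*Proof.* Put $\kappa=\eta/(2M)$ and $C=4M/\kappa$. By Lemma 4.1, we can choose $\varepsilon$ so small that
$$2C^N\sqrt{N\varepsilon}<1\qquad\text{and}\qquad\|P_vP_x-P_{v\wedge x}\|\le C^{-N-1}$$
for all $v,x$ whenever $q\ge1/\varepsilon$.

Take $o\in X$. Let $\chi_v\in L_v$ be the indicator function of $\Gamma_v\setminus X$. By Lemma 2.1, $\|\chi_v\|_2\le\sqrt{N\varepsilon}$.

**A fixed point.** Consider families $f=(f_v)_{v\in W}$ of nonnegative functions $f_v\in L_v$. They form a complete metric space under the norm
$$\|f\|=\max_vC^{\ell(v)}\|f_v\|_2.$$
Define a self-map of this space by
$$\Phi(f)_v=\chi_v+\frac1\kappa\sum_{x>v}P_vf_x+\frac1\kappa\sum_{x\in W}\bigl|P_vf_x-P_{v\wedge x}f_x\bigr|.$$

The first sum contributes at most $M/(\kappa C)=1/4$ to the Lipschitz constant, because $\ell(x)>\ell(v)$. Since $f_x=P_xf_x$, the second contributes at most $C^N(M/\kappa)C^{-N-1}=1/4$. So $\Phi$ has a fixed point $f$, and
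$$\|f\|\le2\|\Phi(0)\|\le2C^N\sqrt{N\varepsilon}<1.$$
In particular, the constant function $f_e$ is less than $1$.

**The core.** Define
$$Y=\{c: f_v(\pi_vc)<1\text{ for all }v\le\delta(o,c)\}.$$
This set contains $o$ and is star-shaped, so it is shellable by Lemma 2.2. It lies in $X$ because $f_v\ge\chi_v$.

To prove density, take an $s$-panel that meets $Y$. Its gate $b$ belongs to $Y$. Put $u=\delta(o,b)$, so that $u<us$. An $s$-neighbour $c$ of $b$ can lie outside $Y$ only if $f_x(\pi_xc)\ge1$ for some $x\le us$ with $x\not\le u$.

Fix such an $x$ and put $y=u\wedge x$, so that $y<x$. The mean of $f_x(\pi_xc)$ over the $s$-neighbours $c$ of $b$ is $(P_uf_x)(b)$. The fixed point equations at $y$ and $u$ give
$$(P_uf_x)(b)\le(P_yf_x)(\pi_yb)+|P_uf_x-P_yf_x|(b)\le\kappa f_y(\pi_yb)+\kappa f_u(b)<2\kappa.$$
By Markov's inequality, this $x$ excludes at most $2\kappa q_s$ chambers. Altogether, at most $2M\kappa q_s=\eta q_s$ chambers of the panel lie outside $Y$. ∎

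## 5. Proof of Theorem A

By the Feit–Higman theorem, the off-diagonal Coxeter matrix entries of a finite thick building lie in $\{2,3,4,6,8\}$. So finitely many types occur in each rank, and it suffices to find a constant for each $(W,S)$. If a constant works, so does every smaller positive one.

We use induction on the rank, rank zero being trivial. Let $\varepsilon_*\in(0,1)$ work for all proper residues. Put
$$\theta=\frac{\varepsilon_*}{4M},\qquad\eta=\frac{\theta^N}{2N}.$$
Choose $\varepsilon\le\min\{\varepsilon_*/2,\ \theta^N/(2M)\}$ small enough for Proposition 4.2 with this $\eta$.

Let $q\ge1/\varepsilon$, and let $X$ be $\varepsilon$-dense. Proposition 4.2 gives a shellable $\eta$-dense subset $Y$. Since $\varepsilon+2M\theta\le\varepsilon_*$, Proposition 3.1 extends its shelling to $X$. ∎

**Corollary 5.1.** *If $\Delta$ is finite and thick of rank $n$, and $q\ge1/\varepsilon_n$, then every $\Delta^0(a)$ is shellable.*

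*Proof.* If a panel contains a chamber opposite $c_0$, then all its chambers but one are opposite $c_0$. Hence $O(a)$ is $(1/q)$-dense. ∎

Similarly, $O(a_1)\cap\dots\cap O(a_j)$ is shellable if $q\ge j/\varepsilon_n$ and $q>jN$. It is nonempty by Lemma 2.1, and hence $(j/q)$-dense.

## 6. A filtration lemma

This section is a version of the filtration argument of Abels and Abramenko; see [Ab, Ma]. We treat two situations together:

* $\Delta$ is spherical, possibly infinite, and $h(c)=w_0\delta(c_0,c)$ for a fixed chamber $c_0$.
* $\Delta$ is one half of a twin building, and $h(c)=\delta^*(c_0,c)$ is the codistance from a fixed chamber of the other half.

In either case, a spherical $J$-residue $R$ has a unique chamber $c_R$ at which $\ell\circ h$ is maximal. Moreover, $h(c)=h(c_R)\delta(c_R,c)$ for $c\in R$ [AB, Chapter 5]. Thus $h(R)$ is a coset of $W_J$. Its shortest element $w(R)$ is attained exactly at the chambers of $R$ opposite $c_R$ in $R$.

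Let $k\ge0$, and assume that all residues of rank at most $k+1$ are spherical buildings. Let $\mathcal P$ be the poset of these residues under inclusion. For $I\subseteq W$, put $\mathcal P_I=\{R\in\mathcal P:w(R)\in I\}$.

**Lemma 6.1.** *The poset $\mathcal P$ is $k$-connected. Suppose also that the complex opposite any chamber in any $R\in\mathcal P$ is spherical. Then $(\mathcal P_I,\mathcal P_{\{e\}})$ is $k$-connected for every nonempty lower set $I$ of the weak order. In particular, $\mathcal P_{\{e\}}$ is $(k-1)$-connected.*

*Proof.* We first prove the statement about pairs. Add the elements of $\mathcal P_I\setminus\mathcal P_{\{e\}}$ in lexicographic order of $(\ell(w(R)),\operatorname{rank}R)$. Distinct elements with the same value are incomparable.

Let $R$ have type $J$, and let $D$ be the set of right descents of $w(R)$. This set is nonempty and disjoint from $J$. Adding $R$ cones off the join of two posets.

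* The earlier residues below $R$ are the proper subresidues containing a chamber opposite $c_R$. They form the dual face poset of an opposite complex, so this poset is $(|J|-2)$-connected.
* The earlier residues above $R$ correspond to the sets $K\supsetneq J$ with $|K|\le k+1$ and $K\cap D\neq\varnothing$. They lie in $\mathcal P_I$ because $I$ is a lower set. The map $K\mapsto J\cup(K\cap D)$ deformation retracts this poset onto the face poset of the $(k-|J|)$-skeleton of the simplex on $D$. So it is $(k-|J|-1)$-connected.

Here the empty space counts as $(-2)$-connected. The join is $(k-1)$-connected, so the pair is $k$-connected.

To see that $\mathcal P$ is $k$-connected, repeat the argument with $h$ replaced by $\delta(o,\cdot)$ for a chamber $o\in\Delta$. The initial poset consists of the residues containing $o$ and is contractible. If $J\ne\varnothing$, the lower poset has the gate of $R$ as its least element and is contractible. If $J=\varnothing$, the upper poset is $(k-1)$-connected as before.

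The last assertion follows by taking $I=W$. ∎

**Corollary 6.2.** *Let $\Delta$ be spherical of rank $n\ge2$, and let $c_0$ be a chamber. Suppose that the complexes opposite chambers in all proper residues are spherical. Then $\Delta^0(c_0)$ is $(n-3)$-connected. If it is spherical, then so is $\Delta^0(a)$ for every face $a$ of $c_0$.*

*Proof.* Take $k=n-2$. Then $\mathcal P_{\{e\}}$ is the dual face poset of $\Delta^0(c_0)$. If the chambers containing $a$ form a $K$-residue, then $O(a)=h^{-1}(I)$ for the standard parabolic subgroup $I=w_0W_Kw_0$. This is a lower set, and $\mathcal P_I$ is the dual face poset of $\Delta^0(a)$. ∎

## 7. Explicit bounds

The next proof uses Gromov's method of averaging over cones, developed for buildings by Lubotzky, Meshulam and Mozes [LMM]. We take the cones in the whole building, so they need not stay in the subcomplex. A related transfer of expansion, from complete multipartite complexes, appears in [CLRTT].

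**Proposition 7.1.** *Let $\Delta$ be finite and thick, of rank $n\ge3$, with $q+1>nM/2$. Let $X$ be a nonempty set of chambers such that each panel meeting $X$ has at most one chamber outside $X$. Then $H^{n-2}(\langle X\rangle;A)=0$ for every abelian group $A$.*

*Proof.* Write $|z|$ for the size of the support of a cochain $z$, and $d$ for the coboundary in $\Delta$. Let $z$ be an $(n-2)$-cocycle of $\langle X\rangle$ with $|z|$ minimal in its cohomology class. Extend it by zero to $\Delta$, and put $\phi=dz$.

Each chamber in the support of $\phi$ lies outside $X$ and belongs to a panel in the support of $z$. Hence
$$|\phi|\le|z|.\tag{7.1}$$

For each base chamber $o$ we construct a cochain $z_o$ with $dz_o=\phi$. For each chamber $c$ not opposite $o$, choose a panel $\tau(c)$ whose gate is $c$. These panels are distinct. Set $z_o=0$ on all other panels. Define $z_o(\tau(c))$, by induction on the distance from $o$ to $c$, so that $(dz_o)(c)=\phi(c)$. This is possible because every other panel of $c$ has value zero or has a gate closer to $o$.

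The coboundary $\phi-dz_o$ is supported on chambers opposite $o$. Each such chamber lies in an apartment with $o$, in which it is the only chamber opposite $o$. Evaluating on the fundamental cycle of that apartment shows that $dz_o=\phi$ there too.

By the Solomon–Tits theorem, the cocycle $z-z_o$ is a coboundary in $\Delta$. Restricting to $\langle X\rangle$ and using minimality gives
$$|z|\le|z_o|\quad\text{for every }o.\tag{7.2}$$

By construction, $z_o(\tau(c))\neq0$ implies that some $b=\pi_vc$, with $v\le u=\delta(o,c)$, lies in the support of $\phi$. We count these configurations using three facts.

* Given $b$ and $v\le u$, there are $q_vq_{v^{-1}u}=q_u$ choices of $(o,c)$.
* Given $u\neq w_0$, there are at most $M/2$ elements $v\le u$. They all lie on one side of any wall that does not separate $e$ from $u$.
* The sum $\sum_{u\ne w_0}q_u$ counts the chambers not opposite a fixed chamber. Since $\tau$ is injective, it is at most the number of panels, which is at most $n|\Delta|/(q+1)$.

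Together with (7.1) and (7.2), these give
$$|z|\le\frac1{|\Delta|}\sum_o|z_o|\le\frac{nM}{2(q+1)}|\phi|\le\frac{nM}{2(q+1)}|z|.$$
Hence $z=0$. ∎

**Proof of Theorem C.** We show by induction on $r$ that the complex opposite a chamber is spherical in every residue of rank $r$, including $\Delta$ itself.

For $r\le3$, the residue is a join of finite classical buildings, and its opposite complex is the join of theirs. Abramenko's theorem applies because $q\ge32$.

For $r\ge4$, Corollary 6.2 shows that the complex is $(r-3)$-connected. Proposition 7.1 and the universal coefficient theorem give $\operatorname{Hom}(H_{r-2},A)=0$ for all $A$, so $H_{r-2}=0$. By the Hurewicz theorem, the complex is $(r-2)$-connected.

Corollary 6.2 now gives the result for every simplex $a$. ∎

**Remark 7.2.** The constant $\varepsilon_n$ must decay at least exponentially. The following example adapts a cochain that I recall from Wild's work on multipartite complexes [Wi].

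Let $n\ge3$ and $V=\mathbb F_2^{n-1}$. In the building of type $A_1^n$ with chamber set $V^n$, take
$$X=\{(x_1,\dots,x_n):x_1+\dots+x_n\ne0\}.$$
Every panel has exactly one chamber outside $X$. The indicator function of the complement is $\prod_{j=1}^{n-1}(1+\sum_ix_{ij})$. Each monomial omits some $x_i$, so this function equals $dz$ for an $\mathbb F_2$-cochain $z$.

Then $z$ is a cocycle on $\langle X\rangle$. It is not a coboundary, because $\langle X\rangle$ contains the full $(n-2)$-skeleton and $dz\ne0$. Thus $\varepsilon_n<1/(2^{n-1}-1)$. In this type, Proposition 7.1 is sharp up to a factor $n$.

## 8. Proof of Theorem B

Corollary 5.1 proves the theorem for finite buildings. In general, $\Delta^0(a)$ is the join of the corresponding complexes in the irreducible factors. It remains to treat infinite irreducible buildings. The genericity argument used for these is standard, and we claim no novelty for it.

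Rank one is trivial. Rank two follows from the connectedness theorem for Moufang polygons and Corollary 6.2. Classical buildings are covered by Abramenko's theorem.

By Tits's classification [Ti], the remaining buildings have type $F_4,E_6,E_7,E_8$, or are non-embeddable of type $C_3$. Each is of one of two kinds:

* the building of a semisimple algebraic group $\mathbf G$ over an infinite field;
* a mixed $F_4$ building, which lies between the buildings of the split group $\mathbf G$ of type $F_4$ over two nested infinite fields.

In both cases the chambers form a Zariski dense subset of the irreducible variety $\mathbf G/\mathbf P$, where $\mathbf P$ is a minimal rational parabolic subgroup. Opposition is an open condition. Write $\Sigma(c,o)$ for the apartment through opposite chambers $c,o$.

Let $c\in O(a)$, and choose a chamber $c_0\supseteq a$ opposite $c$. Let $\mathbf U$ be the unipotent radical of the stabilizer of $c$. Fix an apartment $\Sigma=\Sigma(c,o_1)$. The map $g\mapsto go_1$ identifies $\mathbf U$ with the open cell opposite $c$, and $\Sigma(c,go_1)=g\Sigma$. So the following is a Zariski open condition on $o$:

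> $o$ is opposite $c$, and every chamber of $\Sigma(c,o)$ is opposite $c_0$.

This open set is nonempty. By density, some chamber $c_1$ is opposite every chamber of $\Sigma$. Choose $g\in\mathbf U$ with $gc_1=c_0$. Then $go_1$ satisfies the condition.

Now take finitely many chambers $c\in O(a)$. By irreducibility and density, a single chamber $o\in\Delta$ satisfies all the corresponding conditions. The union of the apartments $\Sigma(c,o)$ is a finite star-shaped subset of $O(a)$. By Lemma 2.2, it generates an $(n-2)$-connected complex.

Thus every finite subcomplex of $\Delta^0(a)$ lies in an $(n-2)$-connected subcomplex, and $\Delta^0(a)$ is spherical. ∎

## 9. Proof of Theorem D

We use the following criterion [Br]. Suppose a group acts cellularly on a $(k-1)$-connected complex, with finitely many orbits of cells and with all cell stabilizers of type $\mathrm F_k$. Then the group is of type $\mathrm F_k$.

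Let $B$ be the stabilizer of a chamber $c_0$ in one half $\Delta_+$. Apply Section 6 to the other half $\Delta_-$. Its residues of rank at most $k+1$ are finite, and their opposite complexes are spherical by Corollary 5.1. By Lemma 6.1, $\mathcal P_{\{e\}}$ is $(k-1)$-connected.

The group $B$ is transitive on the chambers opposite $c_0$, with finite stabilizers. Each residue in $\mathcal P_{\{e\}}$ contains a finite nonempty set of these chambers, so its stabilizer in $B$ is finite. A chain of residues is determined by its types and by one chamber of its smallest member. So $B$ has finitely many orbits of chains in $\mathcal P_{\{e\}}$, and $B$ is of type $\mathrm F_k$.

Finally, $G$ acts with finitely many orbits of chains on the $k$-connected poset $\mathcal P$ of $\Delta_+$. The stabilizer of a chain contains a conjugate of $B$ with finite index, so it is of type $\mathrm F_k$. Hence $G$ is of type $\mathrm F_k$. ∎

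The thickness hypothesis was used only for sphericity in the finite residues, so Theorem C and Abramenko's bounds can replace it. For example, every subdiagram of $E_{10}$ with at most eight nodes is spherical. Hence the Kac–Moody group of type $E_{10}$ over $\mathbb F_q$ is of type $\mathrm F_7$ for every prime power $q\ge2{,}786{,}918{,}400$.
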